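# Abelian varieties over ℚ isogenous to no Jacobian, in every dimension g ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge4$ we construct Hodge generic principally polarized abelian varieties of dimension $g$ over $\mathbb Q$ that are not geometrically isogenous to a Jacobian. Any given finite number of their powers can be required to have the same property. The examples have density one in an explicit family.

## 1. Introduction

Isogenies are taken over $\mathbb C$ and need not respect polarizations. We write *ppav* for principally polarized abelian variety. The word *Jacobian* includes products of Jacobians of smooth curves. Jacobians then form a closed subvariety $\mathcal T_n$, defined over $\mathbb Q$, of the moduli space $\mathcal A_n$. Density in $\mathbb Q^r\subset\mathbb P^r(\mathbb Q)$ refers to ordering by height.

### Previous results

Katz and Oort asked whether, for $g\ge4$, some $g$-dimensional abelian variety over $\overline{\mathbb Q}$ is isogenous to no Jacobian.

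- Chai and Oort [CO] proved this assuming the André–Oort conjecture, and Tsimerman [T] proved it unconditionally. Their examples have complex multiplication.
- Masser and Zannier [MZ] found Hodge generic examples over number fields of degree at most $2^{16g^4}$. They reach $\mathbb Q$ itself in small dimension by using unirationality of $\mathcal A_g$, which is available only for $g\le5$.
- Shankar–Tsimerman gave another proof and a function field analogue. Tsimerman also excluded quotients of low-dimensional Jacobians over $\overline{\mathbb Q}$.
- De Gaay Fortman and Schreieder [GS] showed that no power of a very general complex ppav of dimension $g\ge4$ is isogenous to a Jacobian. De Gaay Fortman and Shankar obtained results on powers over $\overline{\mathbb Q(t)}$, including examples with maximal monodromy for any bounded range of exponents.

To my knowledge, the problem over $\mathbb Q$ was open for $g\ge6$, and the problem for a bounded range of powers was open even over $\overline{\mathbb Q}$. This account and the references are from memory.

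### New results

Fix $g\ge4$. Let $u=(c,d,a,b)$, where $c,d$ are scalars and $a,b$ are polynomials of degrees at most $g$ and $g-2$. Thus $u\in\mathbb A^{2g+2}$. Consider the double cover $\pi:C_u\to E_u$ of smooth projective curves given by
$$E_u:\ y^2=x(x^2+cx+d),\qquad C_u:\ w^2=x\,(a(x)+b(x)y).$$
Let $P_u$ be its Prym variety. Let $O$ be the origin of $E_u$ and $T=(0,0)$, and put
$$A_u=P_u/\langle\pi^*(T-O)\rangle .$$
Over a dense open set $U\subset\mathbb A^{2g+2}_{\mathbb Q}$, specified in §5, this is a family of ppavs of dimension $g$.

**Theorem A.** *Let $g\ge4$ and $m\ge1$. For a density one set of $u\in U(\mathbb Q)$, the ppav $A_u/\mathbb Q$ has the following properties.*

1. *Its Galois image is open in $\mathrm{GSp}_{2g}(\widehat{\mathbb Z})$. In particular, it is Hodge generic and its geometric endomorphism ring is $\mathbb Z$.*
2. *None of $A_u,A_u^2,\dots,A_u^m$ is isogenous to a Jacobian.*

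*These $A_u$ lie in infinitely many isogeny classes.*

The range $g\ge4$ is optimal, since $\mathcal T_g=\mathcal A_g$ for $g\le3$. The arithmetic part of the proof is a general specialization theorem.

**Theorem B.** *Let $U\subset\mathbb A^r_{\mathbb Q}$ be dense and open. Let $A\to U$ be a family of ppavs of dimension $g\ge2$ whose topological monodromy has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$. Let $k\ge1$, and let $Z\subset\mathcal A_{gk}$ be a closed subvariety defined over a number field. Put*
$$\Sigma=\{u\in U(\mathbb C): A_u^k\text{ is isogenous to a member of }Z\}.$$
*If $\Sigma\ne U(\mathbb C)$, then $\Sigma\cap U(\mathbb Q)$ has density zero.*

The proof does not certify any individual $u$, and $m$ must be fixed in advance.

### The method, and a parallel with Zarhin

Zarhin [Z] excludes geometric endomorphisms in three steps. Galois acts on them through its action on torsion points. The resulting group is too large to act nontrivially. Finally, the permutation module of 2-torsion shows that there are no unwanted invariants.

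Our argument for the ppavs isogenous to $A^k$ has a loosely similar outline. Galois again acts through torsion points (§3). These ppavs form an infinite set, and we use equidistribution (§4) and the rigidity theorem of [GS] to reduce to a monodromy-invariant lattice. A permutation action on 2-torsion then shows that this lattice cannot be invariant (§§5–6).

Pink [P] combined large Galois images with equidistribution for a single isogeny class. Here the isogeny class varies. Viewing correspondences inside a product follows Burger–Sarnak and Eskin–Oh. Specializing to the hyperelliptic locus follows [GS].

## 2. Quoted theorems

Besides standard facts about curves and abelian varieties, we use four results.

**(Q1) Landesman–Swaminathan–Tao–Xu [LSTX].** Let $A\to U$ be a family of ppavs of dimension $g\ge 2$ over a dense open subset of $\mathbb P^r_{\mathbb Q}$. Suppose the image of $\pi_1^{\text{ét}}(U)$ in $\mathrm{GSp}_{2g}(\widehat{\mathbb Z})$ is open. Then, on a density one subset of $U(\mathbb Q)$, the Galois image of $A_u$ has bounded index in $\mathrm{GSp}_{2g}(\widehat{\mathbb Z})$.

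**(Q2) Clozel–Ullmo [CU].** Let $Y$ be a connected component of a Shimura variety with adjoint group $G$. A special subvariety $W$ is *strongly special* if it comes from a Shimura subdatum whose group is semisimple and lies in no proper parabolic $\mathbb Q$-subgroup of $G$. It carries a canonical probability measure $\mu_W$ with support $W$. Every sequence of strongly special subvarieties has a subsequence $(W_j)$ such that $\mu_{W_j}\to\mu_W$ weakly, where $W$ is strongly special and contains every $W_j$.

**(Q3) De Gaay Fortman–Schreieder [GS].** Let $X$ be a very general complex hyperelliptic curve of genus $g\ge4$. If a product $\prod_{i=1}^n\operatorname{Jac}(C_i)$, with the $C_i$ smooth of positive genus, is isogenous to $\operatorname{Jac}(X)^k$, then $n=k$ and every $C_i\cong X$. The case $k=1$ goes back to Naranjo–Pirola.

**(Q4) A'Campo [A].** The monodromy of the family of all smooth hyperelliptic curves of genus $g$ has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$.

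## 3. The Galois action on an isogeny class

Let $\Lambda_0=\mathbb Z^{2g}$ with its standard symplectic form $\psi$, and let $V=\Lambda_0\otimes\mathbb Q$. View Siegel space $\mathfrak H_g$ as the set of complex structures $\tau$ on $V_{\mathbb R}$ polarized by $\psi$. The symplectic group acts by $\gamma\cdot\tau=\gamma\tau\gamma^{-1}$. Write $A_\tau=(V_{\mathbb R},\tau)/\Lambda_0$.

Fix $k\ge1$. A *datum* is a pair $D=(M,S)$, where $S$ is a positive definite symmetric form on $\mathbb Q^k$ and $M\subset V\otimes\mathbb Q^k$ is a lattice self-dual for $\psi\otimes S$. There are countably many data. Each gives a ppav
$$B_D(\tau)=(V_{\mathbb R}\otimes\mathbb R^k,\ \tau\otimes1)/M,$$
which is isogenous to $A_\tau^k$ and depends holomorphically on $\tau$. For $\gamma\in\mathrm{Sp}_{2g}(\mathbb Z)$, put $\gamma D=((\gamma\otimes 1)M,S)$. Then
$$B_{\gamma D}(\tau)\cong B_D(\gamma^{-1}\cdot\tau).\tag{1}$$

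**Lemma 1.** *If $\operatorname{End}(A_\tau)=\mathbb Z$, every ppav isogenous to $A_\tau^k$ is some $B_D(\tau)$.*

*Proof.* An isogeny identifies its rational Hodge structure with $V\otimes\mathbb Q^k$. Every Hodge morphism $V\otimes V\to\mathbb Q(1)$ is a multiple of $\psi$, so the polarization is $\psi\otimes S$ for a bilinear form $S$. The Riemann relations make $S$ symmetric and positive definite. Take $M$ to be the integral homology. ∎

For $N\ge1$ put
$$\widehat\Gamma(N)=\ker\big(\mathrm{Sp}_{2g}(\widehat{\mathbb Z})\to\mathrm{Sp}_{2g}(\mathbb Z/N)\big),$$
$$\Gamma_N=\{\gamma\in\mathrm{Sp}_{2g}(\mathbb Z):\gamma\text{ is scalar modulo }2N\}.$$
Call a ppav over a number field $K\subset\mathbb C$ *$N$-large* if the image of $\operatorname{Gal}(\overline K/K)$ on its torsion contains $\widehat\Gamma(N)$. This does not depend on the symplectic basis. An $N$-large ppav has geometric endomorphism ring $\mathbb Z$, because every endomorphism commutes with an open subgroup of $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$.

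**Lemma 2.** *Let $Z\subset\mathcal A_{gk}$ be defined over $K$, and suppose $A_\tau$ has an $N$-large model $A/K$. If $B_D(\tau)\in Z$, then $B_D(\gamma\cdot\tau)\in Z$ for all $\gamma\in\Gamma_N$.*

*Proof.* Replacing $(M,S)$ by $(n^{-1}M,n^2S)$, we may assume $M\supset\Lambda_0^k$. Then $S$ is integral and defines a polarization $\lambda_S$ of $A^k$ over $K$. We have $B_D(\tau)=A^k/\Phi$, where $\Phi=M/\Lambda_0^k$. Its principal polarization is the unique one pulling back to $\lambda_S$. Hence its conjugate by $\sigma\in\operatorname{Gal}(\overline K/K)$ is $A^k/\sigma\Phi$, polarized in the same way.

Let $\gamma\in\Gamma_N$ be congruent to the scalar $z$ modulo $2N$. Then $z^2\equiv1\pmod{2N}$, so $z\equiv\pm1$ modulo each prime power dividing $N$. Therefore $\zeta\gamma\in\widehat\Gamma(N)$ for some $\zeta\in\prod_\ell\{\pm1\}$.

Choose $\sigma$ acting on torsion as $\zeta\gamma$. The scalar $\zeta$ preserves every finite subgroup of $A^k$, so $\sigma\Phi=\gamma\Phi$. Thus $B_{\gamma D}(\tau)$ is a Galois conjugate of $B_D(\tau)$ and lies in $Z$. Now use (1), with $\gamma^{-1}$ in place of $\gamma$. ∎

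Call a subset of a connected complex manifold *negligible* if it lies in a countable union of proper closed analytic subsets.

Consider a holomorphic family of ppavs over a connected manifold $\Omega$, with monodromy group $\Gamma$ of finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$. Let $\tau:\widetilde\Omega\to\mathfrak H_g$ be its period map on the universal cover. Given a closed subvariety $Z\subset\mathcal A_{gk}$, call a datum $D$ *persistent* if $B_D(\tau(\omega))\in Z$ for all $\omega\in\widetilde\Omega$. By (1), **the set of persistent data is $\Gamma$-stable.**

**Lemma 3.**

1. *The set of $\omega$ with $\operatorname{End}(A_{\tau(\omega)})\ne\mathbb Z$ is negligible.*
2. *If no datum is persistent, the set of $\omega$ for which $A_{\tau(\omega)}^k$ is isogenous to a member of $Z$ is negligible.*

*Proof.* For $e\in\operatorname{End}(V)$, the locus where $e$ is a Hodge endomorphism is closed and analytic. Suppose it is all of $\widetilde\Omega$. Then $e$ commutes with all $\Gamma$-conjugates of a given $\tau(\omega)$. By Zariski density, it commutes with all its $\mathrm{Sp}(V_{\mathbb R})$-conjugates. These span a nonzero ideal of the simple Lie algebra $\mathfrak{sp}(V_{\mathbb R})$, hence the whole algebra. So $e$ is scalar, which proves part 1.

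Part 2 follows from part 1 and Lemma 1, since each locus $\{\omega:B_D(\tau(\omega))\in Z\}$ is closed, analytic and proper. ∎

## 4. Proof of Theorem B

The main point is that, among $N$-large varieties, being isogenous to a member of $Z$ passes to archimedean limits. No bound on the degrees of the isogenies is needed.

**Proposition 4.** *Fix $N$, $K$ and a closed subvariety $Z\subset\mathcal A_{gk}$ over $K$. Let $A_j/K$ be $N$-large ppavs of dimension $g$, with each $A_j^k$ isogenous to a member of $Z$. If $A_j\to A_\infty$ in $\mathcal A_g(\mathbb C)$, then $A_\infty^k$ is isogenous to a member of $Z$.*

*Proof.* Choose period points $\tau_j\to\tau_\infty$. By Lemma 1 there are data $D_j=(M_j,S_j)$ with $B_{D_j}(\tau_j)\in Z$.

*Step 1: the ambient space.* Put $G=\mathrm{PGSp}_{2g}\times\mathrm{PGSp}_{2gk}$. Choose neat compact open subgroups of the finite adelic points of the two factors. Take the first inside the image of the level $2N$ principal congruence subgroup of $\mathrm{GSp}_{2g}(\widehat{\mathbb Z})$, and the second inside the image of $\mathrm{GSp}_{2gk}(\widehat{\mathbb Z})$. The resulting Shimura variety has a component
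$$Y=\Gamma'\backslash\mathfrak H_g\times\Gamma''\backslash\mathfrak H_{gk}.$$
Since $\mathbb A_f^\times=\mathbb Q^\times\widehat{\mathbb Z}^\times$, we have $\Gamma'\subset\Gamma_N/\{\pm1\}$ and $\Gamma''\subset\mathrm{Sp}_{2gk}(\mathbb Z)/\{\pm1\}$.

*Step 2: special subvarieties.* A symplectic basis of $M_j$ turns $\gamma\mapsto\gamma\otimes1$ into a $\mathbb Q$-homomorphism $\mathrm{PGSp}_{2g}\to\mathrm{PGSp}_{2gk}$. It also gives an equivariant holomorphic map $\varphi_j:\mathfrak H_g\to\mathfrak H_{gk}$ lifting $B_{D_j}$.

Let $H_j\subset G$ be the graph of the homomorphism, and let $W_j\subset Y$ be the image of the graph of $\varphi_j$. Then $W_j$ is a special subvariety with semisimple group $H_j$.

A real similitude of $\psi\otimes S_j$ that commutes with $\mathrm{Sp}(V_{\mathbb R})\otimes1$ up to scalars commutes with it exactly, because that group is perfect. It therefore equals $1\otimes\beta$ for a similitude $\beta$ of $S_j$. Since $S_j$ is definite, the centralizer of $H_j$ in $G(\mathbb R)$ is compact.

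A semisimple subgroup of a proper parabolic lies in a Levi subgroup, and so centralizes a nontrivial split torus. Hence $H_j$ lies in no proper parabolic $\mathbb Q$-subgroup, and $W_j$ is strongly special.

*Step 3: the limit.* By (Q2), after passing to a subsequence and renumbering, $\mu_{W_j}\to\mu_W$ with $W_1\subset W$. Let $p\in W_1$ be the image of $(\tau_\infty,\varphi_1(\tau_\infty))$. Every neighbourhood of $p$ has positive $\mu_W$-measure, so it meets $W_j$ for all large $j$.

We can therefore choose $\tau_j'\in\mathfrak H_g$ such that the images of $(\tau_j',\varphi_j(\tau_j'))$ tend to $p$. Looking at the two coordinates, we obtain $\gamma_j\in\Gamma_N$ with
$$\gamma_j^{-1}\cdot\tau_j'\to\tau_\infty,\qquad B_{D_j}(\tau_j')\to B_{D_1}(\tau_\infty).$$

The Kobayashi distance on Siegel space is invariant, induces the usual topology, and is not increased by holomorphic maps. Thus
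$$\operatorname{dist}\big(\varphi_j(\tau_j'),\varphi_j(\gamma_j\cdot\tau_j)\big)\le\operatorname{dist}(\gamma_j^{-1}\cdot\tau_j',\tau_j)\longrightarrow0 .$$
It follows that $B_{D_j}(\gamma_j\cdot\tau_j)\to B_{D_1}(\tau_\infty)$ in $\mathcal A_{gk}(\mathbb C)$.

Every term of this sequence lies in $Z$, by Lemma 2. Since $Z$ is closed, it contains $B_{D_1}(\tau_\infty)$, which is isogenous to $A_\infty^k$. ∎

*Proof of Theorem B.* Let $Z$ be defined over $K$. The closure of the topological monodromy is open in $\mathrm{Sp}_{2g}(\widehat{\mathbb Z})$, and the similitude character is the cyclotomic character. So (Q1) applies.

Restricting from $\mathbb Q$ to $K$ multiplies the index of a Galois image by at most $[K:\mathbb Q]$. The group $\mathrm{Sp}_{2g}(\widehat{\mathbb Z})$ is topologically finitely generated, so it has only finitely many open subgroups of bounded index. Hence there are a single $N$ and a density one set $\mathcal G\subset U(\mathbb Q)$ such that $A_u/K$ is $N$-large for all $u\in\mathcal G$.

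Since $\Sigma\ne U(\mathbb C)$, no datum is persistent. By Lemma 3, $\Sigma$ is locally negligible. A nonzero holomorphic function on a ball in $\mathbb C^r$ vanishes only on a null set of its real points. So $\Sigma\cap U(\mathbb R)$ has Lebesgue measure zero.

Let $F$ be the closure of $\Sigma\cap\mathcal G$ in $\mathbb P^r(\mathbb R)$. Proposition 4 gives
$$F\subset(\Sigma\cap U(\mathbb R))\ \cup\ (\mathbb P^r\setminus U)(\mathbb R).$$
Thus $F$ is a compact null set. The cone over $F$ meets $[-1,1]^{r+1}$ in a compact null set, which has Jordan content zero. The cone therefore contains $o(B^{r+1})$ integer vectors of sup norm at most $B$.

The number of points of $U(\mathbb Q)$ of height at most $B$ has order $B^{r+1}$. So $\Sigma\cap\mathcal G$ has density zero, and hence so does $\Sigma\cap U(\mathbb Q)$. ∎

## 5. The Prym family

Return to the curves of §1. Put
$$h=a(x)+b(x)y,\qquad R(x)=a(x)^2-b(x)^2\,x(x^2+cx+d).$$
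Let $U^+\subset\mathbb A^{2g+2}$ be the open set on which:

- $\deg a=g$ and $c^2-4d\ne0$;
- $R$ is separable and coprime to $x(x^2+cx+d)$.

Put $U=U^+\cap\{d\ne0\}$ and $\Delta=U^+\cap\{d=0\}$. We check in §5.2 that $\Delta$ is nonempty, and hence so is $U$.

### 5.1 Lattices and 2-torsion

Let $u\in U$. The function $h$ has norm $R$, so it has $2g$ simple zeros and a pole of order $2g$ at $O$. Also $\operatorname{div}(x)=2T-2O$. Thus $\pi$ has exactly $2g$ branch points, $C_u$ has genus $g+1$, and $P_u$ has dimension $g$. These curves and their Prym varieties form smooth families over $U$, defined over $\mathbb Q$.

Let $\iota$ be the covering involution and $\mathsf H=H_1(C_u,\mathbb Z)$. Let $V$ be the anti-invariant part of $\mathsf H\otimes\mathbb Q$, with its intersection form $\psi$. Put $\operatorname{pr}=(1-\iota)/2$. The lattice of $P_u$ is $\Lambda=\mathsf H\cap V$. Since $\mathsf H$ is unimodular, the dual lattice is $\Lambda^\vee=\operatorname{pr}(\mathsf H)$.

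The map $\pi_*:\mathsf H\to H_1(E_u,\mathbb Z)$ has kernel $\Lambda$. It is surjective, because a ramified double cover factors through no nontrivial unramified cover. Its adjoint $\pi^*$ therefore has primitive image, which must be the invariant lattice $\mathsf H^\iota$. Since $\pi_*\pi^*=2$, we obtain a monodromy-equivariant isomorphism
$$\theta:\Lambda^\vee/\Lambda\ \xrightarrow{\sim}\ H_1(E_u,\mathbb F_2)=E_u[2],\qquad \operatorname{pr}(\alpha)\mapsto\pi_*\alpha\bmod2.\tag{2}$$
Its inverse is $\pi^*:E_u[2]\to P_u$.

Each of the three lattices strictly between $\Lambda$ and $\Lambda^\vee$ is self-dual. Indeed, it has the form $\Lambda+\mathbb Zv$, so the alternating form is integral on it, and comparing indices gives unimodularity.

The lattice corresponding to $T$ is $\Lambda_0=H_1(A_u,\mathbb Z)$. Thus the polarization of $P_u$ descends uniquely to a principal polarization of $A_u$. Since $T$ is a rational section, $A\to U$ is a family of ppavs over $\mathbb Q$.

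### 5.2 The divisor $d=0$

For $d=0$, the cubic $E_u$ is normalized by $x=s^2-c$, $y=s(s^2-c)$. The double cover becomes
$$X_u:\ w^2=(s^2-c)f(s),\qquad f(s)=a(s^2-c)+s(s^2-c)\,b(s^2-c).$$
We have $R(s^2-c)=f(s)f(-s)$. For $u\in\Delta$, the curve $X_u$ is therefore smooth and hyperelliptic of genus $g$.

For $c=1$, as $a,b$ vary, $f$ runs through the vector space
$$\{f:\deg f\le2g,\ f(1)=f(-1)\}.$$
The choice $f=s^{2g}-2+\epsilon s(s^2-1)$, with $\epsilon\ne0$ small, gives a point of $\Delta$.

Every hyperelliptic curve of genus $g$ can be written $w^2=z_1z_2Q(z_1,z_2)$, with $Q$ a binary form of degree $2g$. After rescaling $z_1$ we may assume $Q(1,0)=Q(0,1)$. Then $f(s)=Q(s+1,s-1)$ lies in the vector space above. Hence **$\Delta$ dominates the moduli space of hyperelliptic curves of genus $g$.**

The next lemma is an instance of Beauville's degeneration of Prym varieties. We prove it because we need the integral lattice.

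**Lemma 5.** *The polarized variation of Hodge structure $V$ extends from $U(\mathbb C)$ to $U^+(\mathbb C)$, and its restriction to $\Delta$ is $H_1(X_u,\mathbb Q)$. For $u\in\Delta$, the lattice $L=H_1(X_u,\mathbb Z)\subset V$ is not invariant under the monodromy of $U^+(\mathbb C)$.*

*Proof.* Fix $u\in\Delta$. Then $c\ne0$ and $h(T)=a(0)\ne0$. Away from $T$, the double covers extend smoothly across $d=0$. Near $T$, choose $\sqrt h$ and put $\xi=w/\sqrt h$ and $\eta=y/\xi$. The family is then given by
$$\eta^2=\xi^4+c\xi^2+d,\qquad x=\xi^2,\quad y=\xi\eta,\qquad\iota(\xi,\eta)=(-\xi,-\eta).$$
In the coordinates $z_\pm=\eta\pm\xi\sqrt{c+\xi^2}$ this reads $z_+z_-=d$, and $\iota$ negates both coordinates.

So the curves extend to a nodal family. The fibre at $u$ is $X_u$ with the two Weierstrass points $s=\pm\sqrt c$ identified. On a nearby smooth fibre $C_t$, the involution rotates the neck, so it fixes the class $\delta$ of the vanishing cycle.

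Represent $\alpha\in H_1(X_u,\mathbb Z)$ by a cycle avoiding small discs around those two points. Transport it to a cycle $\tilde\alpha$ on $C_t$, whose class is well defined modulo $\delta$. The involution acts by $-1$ on $H_1(X_u)$, so
$$\operatorname{pr}(\tilde\alpha)\in\tilde\alpha+\tfrac12\mathbb Z\delta,\qquad \tilde\alpha\cdot\delta=0.$$
Thus $\alpha\mapsto\operatorname{pr}(\tilde\alpha)$ is well defined and preserves intersection forms. By dimension, it is an isomorphism $H_1(X_u,\mathbb Q)\to V$. The family with the necks removed is topologically trivial near $u$, so these maps extend the local system across $\Delta$.

The anti-invariant sections of the relative dualizing sheaf form a holomorphic vector bundle of rank $g$ on the base. Its fibre at $u$ is $H^0(X_u,\Omega^1)$, since an anti-invariant differential has zero residue at a fixed point of $\iota$. Periods along the cycles $\tilde\alpha$ are holomorphic in the parameters, as these cycles avoid the node. At $u$ they are the periods of $X_u$. This proves the first assertion.

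Now view $L$ inside the nearby fibre at $t$. It is self-dual and contained in $\Lambda^\vee$, so it contains $\Lambda$ with index two.

Let $e_1,e_2$ be the roots of $x^2+cx+d$ at $t$, with $e_1$ close to $0$. Let $\varepsilon\in H_1(E_t,\mathbb F_2)$ be the nonzero class of the loop lying over the segment $[0,e_1]$. The cycles $\pi_*\tilde\alpha$ avoid this loop. By (2), $\theta(L/\Lambda)$ lies in $\varepsilon^\perp=\{0,\varepsilon\}$, and so
$$\theta(L/\Lambda)=\{0,\varepsilon\}.$$
As a 2-torsion point, $\varepsilon=(e_1,0)-(0,0)=(e_2,0)$.

Monodromy acts on $E_t[2]$ by permuting the roots $0,e_1,e_2$. Since $c^2-4d$ is not a square in $\mathbb C(U)$, some loop in $U(\mathbb C)$ interchanges $e_1$ and $e_2$. That loop moves $\varepsilon$, and therefore moves $L$. ∎

**Lemma 6.** *The monodromy groups of $X\to\Delta$ and of $A\to U$ have finite index in the respective integral symplectic groups.*

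*Proof.* Add a level 3 structure. By §5.2, a connected finite étale cover of $\Delta$ then dominates a component of the fine moduli space of hyperelliptic curves with level 3 structure. A dominant morphism of smooth connected complex varieties has finite-index image on fundamental groups. So (Q4) gives the claim for $\Delta$.

The map $\pi_1(U(\mathbb C))\to\pi_1(U^+(\mathbb C))$ is surjective. By Lemma 5, the monodromy group of $U$ equals that of $U^+$ and contains that of $\Delta$. It thus contains a finite-index subgroup of $\mathrm{Sp}(L)$. It also preserves $\Lambda_0$, and $\mathrm{Sp}(\Lambda_0)$ is commensurable with $\mathrm{Sp}(L)$. ∎

## 6. Proof of Theorem A

**Proposition 7.** *For each $k\ge1$ there is $u\in U(\mathbb C)$ such that $A_u^k$ is not isogenous to a Jacobian.*

*Proof.* By Lemmas 5 and 6, the family extends holomorphically to $\Omega=U^+(\mathbb C)$, with monodromy group $\Gamma$ of finite index. By Lemma 3, it suffices to show that no datum is persistent for $Z=\mathcal T_{gk}$.

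Choose $u\in\Delta(\mathbb C)$ such that $X=X_u$ satisfies the conclusion of (Q3) and $\operatorname{End}(\operatorname{Jac}X)=\mathbb Z$. This is possible by §5.2 and by Lemmas 6 and 3 applied to $\Delta$. Use $u$ as base point. Let $\tau$ be its period point and put $L=H_1(X,\mathbb Z)\subset V$.

Suppose $D=(M,S)$ is persistent. Then $B_D(\tau)$ is a product of Jacobians isogenous to $\operatorname{Jac}(X)^k$. By (Q3), it is isomorphic to $\operatorname{Jac}(X)^k$. Such an isomorphism gives a Hodge automorphism of $V\otimes\mathbb Q^k$ carrying $L\otimes\mathbb Z^k$ to $M$. Since $\operatorname{End}(\operatorname{Jac}X)=\mathbb Z$, this automorphism lies in $1\otimes\mathrm{GL}_k(\mathbb Q)$. Hence
$$M=L\otimes M_0\quad\text{for some lattice }M_0\subset\mathbb Q^k.$$

For every $\gamma\in\Gamma$, the datum $\gamma D$ is also persistent. The same argument gives
$$\gamma L\otimes M_0=L\otimes M_\gamma$$
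for some lattice $M_\gamma\subset\mathbb Q^k$. Applying a nonzero linear form to the second factor shows that $\gamma L=qL$ for some positive rational $q$. Since $\det\gamma=1$, we have $q=1$.

Thus $L$ is $\Gamma$-invariant, contradicting Lemma 5. ∎

*Proof of Theorem A.* Lemma 6 and (Q1) give open Galois image on a density one set. Hodge genericity follows from Deligne's theorem that the connected $\ell$-adic monodromy group lies in the Mumford–Tate group.

By Lemma 6 and Proposition 7, Theorem B applies to $Z=\mathcal T_{gk}$ for each $k=1,\dots,m$. Removing these $m$ sets of density zero gives property 2.

Finally, fix one of the resulting varieties $A'$. By Lemma 1, only countably many ppavs are isogenous to it. The moduli map of our family is nonconstant, since its monodromy is infinite. So Theorem B applies with $k=1$ and $Z=\{A'\}$, and the parameters in the isogeny class of $A'$ have density zero. Finitely many such classes cannot cover a set of density one. ∎
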